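\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M}
\newcommand{\Ku}{\mathrm{Ku}}
\newcommand{\eps}{\epsilon}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}

\title{LYAPUNOV EXPONENTS OF PLANAR GAUSSIAN FLOWS WITH TWO RELAXATION TIMES AT LARGE KUBO NUMBER}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Lagrangian Lyapunov exponent $\lambda$ of an incompressible Gaussian flow, on the plane or the two-torus, when the correlation time $\tau_c$ is long compared with the turnover time. Their ratio is the Kubo number $\Ku$. For Ornstein--Uhlenbeck fields we prove that $\lambda\tau_c\sim\Lambda\,\Ku^{2/3}$, with an explicit constant $\Lambda>0$. If the field has a second relaxation time of order $\Ku^\gamma$ turnover times, $0\le\gamma<1$, we obtain exact asymptotics with exponent $\frac23(1-\gamma)$. If the field is smooth on the scale $\tau_c$, then $\lambda\tau_c=o(\log\Ku)$. The law $\Ku^{1/2}\ln\Ku$ predicted for the Kolmogorov entropy of such flows is therefore false. As an application we consider the two dimensional Navier--Stokes equations forced on their lowest modes. As the viscosity $\nu$ vanishes, $\lambda$ has a positive limit if the forcing is white in time, and decays like $\nu^{1/3}$ if it is colored.
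\end{abstract}

\section{Introduction}

A particle carried by a random velocity field feels two time scales: the correlation time $\tau_c$ of the field and the time needed to cross one correlation length. Their ratio is the Kubo number $\Ku$. When it is small, the field can be replaced by white noise. Pavliotis and Stuart \cite{PS} justified this for inertial particles in an infinite dimensional Ornstein--Uhlenbeck field. They found that the limit depends on how $\tau_c$ compares with a second relaxation time; see \cite{CFX} for a recent continuation. The rate $\lambda$ at which nearby particles separate is explicit for isotropic white noise flows \cite{LJ}, and it corresponds to $\lambda\tau_c\asymp\Ku^2$.

The opposite regime, $\Ku\gg1$, arises for drifts and field lines in magnetized plasmas and for planar flows dominated by long-lived vortices. A frozen planar flow is integrable and has no exponential separation, so the problem is to find how quickly $\lambda$ vanishes. In this literature $\lambda$ is called the Kolmogorov entropy. Arguments based on the percolation of streamlines \cite{GIK}, \cite[eq.~(4.55)]{I} led to the prediction of a universal law
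\begin{equation}\label{isi}
\lambda\tau_c\asymp\Ku^{1/2}\ln\Ku .
\end{equation}
The simulations of \cite{MBZ} disagree. They show logarithmic growth up to $\Ku\approx30$ and slower growth beyond. To our knowledge, neither the order of $\lambda$ nor the validity of \eqref{isi} has been established rigorously for such flows.

We first describe our results informally. Measure time in turnover times, so that $\tau_c=\Ku=1/\omega$. Let the stream function solve
\[
\tau\,\partial_t^2\psi+\partial_t\psi=-\omega\psi+\sqrt\omega\,\partial_tW,
\]
where $W$ is a Wiener process, smooth and homogeneous in space. For $\tau=0$ this is a field of the type used in \cite{PS}. In general it has two relaxation times, roughly $\tau$ and $1/\omega$. As in \cite{PS}, their relative size decides the outcome, although here both belong to the field and the particles are massless. As $\Ku\to\infty$,
\[
\lambda\tau_c\ \begin{cases}
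\ \sim\Lambda_\tau\,\Ku^{2/3}, & \tau\ge0\text{ fixed},\\[2pt]
\ \sim\Lambda_*\,\Ku^{\frac23(1-\gamma)}, & \tau=\Ku^\gamma,\quad 0<\gamma<1,\\[2pt]
\ =o(\log\Ku), & \tau=\Ku .
\end{cases}
\]
The constants are positive and are given by integrals along the streamlines of the frozen field. The last line also holds for fields $\Psi(\omega t,x)$ with $\Psi$ smooth, stationary and Gaussian, which is the setting of \eqref{isi}. So there is no universal exponent, and for smooth fields the growth is slower than logarithmic, as the simulations suggested.

Positivity of $\lambda$ at fixed parameters is known for classes of Ornstein--Uhlenbeck fields \cite{CGXM} and for stochastic Navier--Stokes flows \cite{BBP,CZ}. Those results give no rates. Hairer and Stacy \cite{HS} treat linear systems with slowly varying Ornstein--Uhlenbeck coefficients and show that the exponent tends to the mean of the frozen exponents. In our problem that mean is zero.

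The closest earlier work is that of Baxendale and Goukasian \cite{BG} and Baxendale \cite{B}. They prove a two-thirds law for a fixed planar Hamiltonian with a single critical point, perturbed by small white noise; separatrices are discussed heuristically in \cite{LK}. From \cite{BG} and \cite{PW} we take the moving frame and the nilpotent model equation, and our constants have the same structure as theirs. Here the noise acts on the Hamiltonian and not on the particle. The Hamiltonian is random, it has saddles, and in the plane its streamlines can be arbitrarily long. Our main new tool is a quadratic form on tangent vectors that remains regular at stagnation points. It controls the separatrices without any analysis of how they are crossed.

Section \ref{s:res} contains the model and the theorems, and section \ref{s:pre} the preliminary estimates. In section \ref{s:block} we identify the linearized flow over times of order $1/\lambda$. The theorems are proved in section \ref{s:proofs} and applied in section \ref{s:app}. Section \ref{s:con} lists what remains open.

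\section{Description of the Flow and Statement of Main Results}\label{s:res}

\subsection{The Model}
Let $\M$ be the plane or a flat two-torus, and let $|x|$ be the distance to the origin. Let $\mu$ be a finite symmetric measure on the nonzero wave vectors of $\M$. Let $A$ be a Fourier multiplier with even symbol $\alpha(k)>0$. Let $W$ be a Wiener process with
\[
\E\,W(1,x)W(1,x')=\int2\alpha(k)\cos k\cdot(x-x')\,\mu(dk).
\]
For $\omega\in(0,1)$ and $\tau\ge0$, the stream function is the stationary solution of
\begin{equation}\label{field}
\tau\,\partial_t^2\psi+\partial_t\psi=-\omega A\psi+\sqrt\omega\,\partial_tW .
\end{equation}
The field $\psi_t=\psi(t,\cdot)$ is centered and Gaussian, with spectral measure $\mu$ for all $\omega$ and $\tau$. If $\tau>0$, then $\zeta=\partial_t\psi$ exists and $\zeta_t$ has spectral measure $(\omega/\tau)\alpha\mu$.

The velocity is $v=\nabla^\perp\psi=(\partial_2\psi,-\partial_1\psi)$. The trajectory and its linearization solve
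\[
\dot X=v(t,X),\quad X_0=0,\qquad \dot M=\nabla v(t,X)M,\quad M_0=I .
\]
We study
\begin{equation}\label{lam}
\lambda=\lim_{t\to\infty}t^{-1}\,\E\log\|M_t\| .
\end{equation}
By stationarity (section \ref{s:lag}) and Kingman's theorem, this limit exists and is the mean of the almost sure limit of $t^{-1}\log\|M_t\|$.

We always assume that, for some $c>0$ and all $n$ and $x\in\M$,
\begin{equation}\label{a1}
\int(1+|k|+\alpha(k))^n\mu(dk)<\infty,\qquad
\int(1-\cos k\cdot x)\,\mu(dk)\ge c\min(1,|x|^2).
\end{equation}
Let $B_R$ be the ball of radius $R$ about the origin. The next condition is void on the torus. In the plane it asks that, for some $C,c>0$,
\begin{equation}\label{a2}
\Prob\big(\text{a component of }\{\psi_0\ge0\}\text{ meets }B_1\text{ and }\R^2\setminus B_R\big)\le CR^{-c}.
\end{equation}
One statement also uses the following:
\begin{equation}\label{a3}
\text{almost surely, distinct critical points of $\psi_0$ have distinct values.}
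\end{equation}
In the plane, all three conditions hold for the covariance $e^{-|x|^2/2}$ and, say, $\alpha=1$ or $\alpha=|k|^2$. Indeed, \eqref{a2} is the one-arm estimate of \cite{BGa}, extended to a large class of positively correlated fields in \cite[Theorem 4.7]{MV}. Condition \eqref{a3} holds because it excludes five nondegenerate Gaussian equations in four unknowns. On the torus, the four mode field of section \ref{s:ns} satisfies all three.

\subsection{Statement of Main Results}
Under \eqref{a1} and \eqref{a2}, the streamline $\cC$ of $\psi_0$ through the origin is almost surely a closed curve without critical points (Lemma \ref{l:h}). Let $x(t)$ be the motion along $\cC$ in the frozen field, $\cT$ its period, and $\Omega=2\pi/\cT$. Let $\cT'$ be the derivative of the period of neighboring streamlines with respect to the value of $\psi_0$. Define
\[
S=-\frac{\cT'}{\cT},\qquad
w_j=\int2\alpha(k)\Big|\frac1\cT\int_0^\cT e^{i(k\cdot x(t)-j\Omega t)}dt\Big|^2\mu(dk),\quad j\in\mathbb Z .
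\]
Thus $S$ is the shear, and $w_j$ is the variance of the $j$th harmonic of the noise along $\cC$. Put
\[
V_\tau=\sum_{j\ne0}\frac{j^2\Omega^2}{1+\tau^2j^2\Omega^2}\,w_j,\qquad
V_*=\sum_{j\ne0}w_j,\qquad
\lambda_0=\frac{6^{1/3}\sqrt\pi}{2\,\Gamma(1/6)}\approx0.289 .
\]

\begin{theorem}\label{t1}
Assume \eqref{a1} and \eqref{a2}, and fix $\tau\ge0$. Then
\[
\lim_{\omega\to0}\omega^{-1/3}\lambda=\Lambda_\tau:=\lambda_0\,\E\big[(S^2V_\tau)^{1/3}\big]\in(0,\infty).
\]
\end{theorem}

\begin{theorem}\label{t2}
Assume \eqref{a1} and \eqref{a2}. Let $\tau\asymp\omega^{-\gamma}$ with $0<\gamma<1$. Then
\[
\lim_{\omega\to0}(\omega/\tau^2)^{-1/3}\lambda=\Lambda_*:=\lambda_0\,\E\big[(S^2V_*)^{1/3}\big]\in(0,\infty).
\]
\end{theorem}

The last theorem concerns fields $\psi(t,x)=\Psi(\omega t,x)$, where $\Psi$ does not depend on $\omega$ and is of one of two types.
\begin{itemize}
\item[(a)] $\Psi$ solves \eqref{field} with $\omega=1$ and $\tau=\tau_0>0$. Equivalently, $\psi$ solves \eqref{field} with $\tau=\tau_0/\omega$.
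\item[(b)] $\Psi$ is any smooth centered stationary Gaussian field on $\R\times\M$ such that $\Psi(0,\cdot)$ has spectral measure $\mu$.
\end{itemize}

\begin{theorem}\label{t3}
Assume \eqref{a1}, and let $\Psi$ be of type {\rm(a)} or {\rm(b)}. Then $\lambda\le C\omega\log(1/\omega)$ for $\omega\le1/2$. If \eqref{a2} and \eqref{a3} also hold, then
\[
\lim_{\omega\to0}\frac{\lambda}{\omega\log(1/\omega)}=0 .
\]
\end{theorem}

\subsection{Remarks on the Theorems}
Consider two close particles on neighboring streamlines. The shear turns their transverse separation into a longitudinal one. The noise then changes $\psi$ by slightly different amounts at the two particles, which creates new transverse separation. If the noise has strength $\omega V$, this cycle has growth rate of order $(\omega S^2V)^{1/3}$. Only the harmonics of the orbital motion contribute to $V$, and the second relaxation time damps them by the factor $(1+\tau^2j^2\Omega^2)^{-1}$. For fixed $\tau>0$ the constant therefore depends on the whole spectrum along the streamline, much as the drift correction does in the resonant case of \cite{PS}.

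The shear diverges near separatrices, and its local density has a logarithmically divergent mean. The main work is to show that separatrices nevertheless do not contribute in Theorems \ref{t1} and \ref{t2}. We do this by proving that the growth over a time of order $1/\lambda$ is bounded in $L^r$ for some $r>1$. Convergence in probability on a typical streamline is then enough.

Theorem \ref{t3} refutes \eqref{isi} for the Lyapunov exponent. It says nothing about the growth rate of the length of a material line, which can be larger.

\section{Preliminary Results}\label{s:pre}

Constants $C,c>0$ do not depend on $\omega$, which is taken small. We write $\|\cdot\|_q$ for the norm of $L^q(\Prob)$, and $\cF_t$ for the $\sigma$-algebra generated by the field up to time $t$. In Theorems \ref{t1} and \ref{t2} we put
\[
\kappa=\eps=\omega^{1/3}\quad(\tau=0),\qquad
\kappa=(\omega/\tau^2)^{1/3},\quad\eps=(\omega\tau)^{1/6}\quad(\tau>0).
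\]
Both $\kappa$ and $\eps$ are comparable to positive powers of $\omega$. For $\tau>0$ we have $\sqrt\omega/\tau=\kappa^{3/2}$ and $\omega/\tau=\kappa^2\eps^2$. In Theorem \ref{t3} we put $\kappa=\omega$.

\subsection{The Lagrangian Formulation}\label{s:lag}
We use two standard facts.

First, because the flow is stationary, homogeneous and incompressible, the shifted field $\psi(t+\cdot,X_t+\cdot)$ has the same law as $\psi$ for every $t$ \cite{PSt,Z}. We call this Lagrangian stationarity.

Second, $\nabla\psi_0(0)$ is a nondegenerate Gaussian vector by \eqref{a1}. Hence $\psi_0$ is almost surely a Morse function, and the Kac--Rice formula holds \cite[Chapter 6]{AW}. To state it, let $\psi^0$ be $\psi_0$ conditioned on $\nabla\psi_0(0)=0$. For measurable $F\ge0$, the expected sum of $F(\psi_0(y+\cdot))$ over critical points $y$, per unit area, equals
\[
c\,\E\big[\,|\det\nabla^2\psi^0(0)|\,F(\psi^0)\big].
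\]
The Hessian at the origin is independent of the gradient. Its determinant has mean zero, and it is almost surely nonzero because $\mu$ is not carried by a line. It follows that saddles occur with positive probability. It also follows that a property which almost surely holds at every critical point of $\psi_0$ holds almost surely at the origin for $\psi^0$.

Fields written without arguments are evaluated at $(t,X_t)$. We put
\[
p=v,\qquad n=\nabla\psi,\qquad G=\nabla v .
\]
Then $|n|=|p|$ and $n\cdot p=0$. The law of $(p_t,G_t)$ does not depend on $t$ or $\omega$, and $p_t$ is independent of $G_t$. We measure tangent vectors at time $t$ in the norm
\begin{equation}\label{norm}
N_t(\xi)^2=\frac{(n_t\cdot\xi)^2}{\kappa^2}+\frac{|\xi|^2}{|p_t|^2+\kappa},
\end{equation}
and we set
\[
Y_T(\xi)=\log\frac{N_T(M_T\xi)}{N_0(\xi)},\qquad Z_T=\sup_{\xi\ne0}|Y_T(\xi)| .
\]
For all $\xi\ne0$,
\begin{equation}\label{equiv}
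\big|\log\big(N_t(\xi)/|\xi|\big)\big|\le C\log(1/\kappa)+C\log(2+|p_t|).
\end{equation}
So \eqref{lam} may be computed in these norms. By subadditivity and Lagrangian stationarity,
\begin{equation}\label{sub}
\lambda\le T^{-1}\,\E Z_T\qquad\text{for every }T>0 .
\end{equation}

\subsection{Estimates on the Stream Function}
Let $U_s$ be the component of $\{|\psi_0-\psi_0(0)|<s\}$ that contains the origin. Define
\[
h=\sup\{s\in(0,1]:\ U_s\text{ is bounded and }|\nabla\psi_0|\ge s\text{ on }U_s\},
\]
with $h=0$ if there is no such $s$.

\begin{lemma}\label{l:h}
Under \eqref{a1} and \eqref{a2}, $\Prob(h<s)\le Cs^c$. In particular, $\cC$ is almost surely a closed curve without critical points.
\end{lemma}

\begin{proof}
Let $s$ be small and $R=s^{-1/20}$. If $|\psi_0(0)|\ge s$, then $\psi_0$ has constant sign on $U_s$. By \eqref{a2} and symmetry, $U_s\subset B_R$ outside an event of probability $Cs^c$. On the torus this inclusion is automatic. By Markov's inequality on unit balls, $\|\psi_0\|_{C^2(B_{R+1})}\le R$ outside an event of probability $C/R$.

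Fix an $s$-net of $B_R$ with at most $CR^2s^{-2}$ points. If both bounds above hold and $h<s$, then some point $z$ of the net satisfies
\[
|\nabla\psi_0(z)|+|\psi_0(z)-\psi_0(0)|\le CRs .
\]
If $|z|\le s^{1/4}$, this forces $|\nabla\psi_0(0)|\le CRs^{1/4}$, which has probability at most $CR^2s^{1/2}$.

Now let $|z|>s^{1/4}$. The variable $\frac12(\psi_0(0)+\psi_0(2z))-\psi_0(z)$ is independent of the pair $(\nabla\psi_0(z),\psi_0(0)-\psi_0(2z))$. Hence the conditional variance of $\psi_0(0)-\psi_0(z)$ given $\nabla\psi_0(z)$ is at least
\[
\int(1-\cos k\cdot z)^2\mu(dk)\ge cs,
\]
by \eqref{a1} and the Cauchy--Schwarz inequality. Each such $z$ therefore has probability at most $C(Rs)^3s^{-1/2}$. The sum over the net is at most $CR^5s^{1/2}=Cs^{1/4}$.
\end{proof}

Fix an integer $K\ge1$ and let $B=B_{2\kappa^{-2}}$. Let $\cE_K$ be the event that, for all $0\le t\le K/\kappa$,
\begin{itemize}
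\item[(i)] $|X_t|\le\kappa^{-2}$;
\item[(ii)] $\|\psi_t-\psi_0\|_{C^3(B)}+|\psi_t(X_t)-\psi_0(0)|\le2K\eps^{1/2}$;
\item[(iii)] $\|\zeta_t\|_{C^3(B)}\le\kappa\eps^{1/2}$, if $\tau>0$.
\end{itemize}

\begin{lemma}\label{l:good}
In the setting of Theorems \ref{t1} and \ref{t2}, $\Prob(\cE_K^c)=O(\kappa^q)$ for every $q$. On $\cE_K\cap\{h>\eps^{1/4}\}$ we have $|p_t|\ge h/2$ for $0\le t\le K/\kappa$.
\end{lemma}

\begin{proof}
Let $T=K/\kappa$. The integral $\int_0^T|p_t|\,dt$ is $O(1/\kappa)$ in every $L^q$, which gives (i).

Let $\tau>0$. The Gaussian field $\zeta/(\kappa\eps)$ and its space derivatives have bounded variances. By \eqref{field}, and since $\tau$ is bounded below, their mean square increments over times $|t-s|\le1$ are at most $C|t-s|$. By the Kolmogorov criterion, their suprema over a unit space-time cube have moments bounded uniformly in $\omega$. Markov's inequality and a union bound over polynomially many cubes give (iii). Then (ii) follows, because $\frac d{dt}\psi_t(X_t)=\zeta$.

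Let $\tau=0$. Then $d[\psi_t(X_t)]=-\omega A\psi\,dt+\sqrt\omega\,W(dt,X_t)$. By the Burkholder--Davis--Gundy and Sobolev inequalities, the supremum over $t\le T$ of the left side of (ii), with $B$ replaced by a unit ball, is $O(\sqrt{\omega T})=O(\eps)$ in every $L^q$. The same union bound gives (ii).

Finally, (ii) gives $|\psi_0(X_t)-\psi_0(0)|\le2K\eps^{1/2}$. If $h>\eps^{1/4}$, the path therefore stays in $U_s$ for all $s\in(\eps^{1/4},h)$. So $|\nabla\psi_0(X_t)|\ge h$, and $|p_t|\ge h/2$ by (ii).
\end{proof}

When $\zeta$ exists, we define
\[
I_t=\int_0^tp\cdot\nabla\zeta\,ds,\qquad J_t=I_t-\zeta(t,X_t)+\zeta(0,0),
\]
and
\[
H=\sup_{0\le s<t\le1/\kappa}\frac{|J_t-J_s|}{\kappa\,(\kappa(t-s))^{1/3}} .
\]

\begin{lemma}\label{l:H}
In Theorems \ref{t1} and \ref{t2} with $\tau>0$, and in Theorem \ref{t3}, every moment of $H$ is bounded uniformly in $\omega$.
\end{lemma}

\begin{proof}
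By Lagrangian stationarity and the Kolmogorov criterion, it suffices to show that $\|J_t\|_q\le C_q\kappa^{3/2}t^{1/2}$ for $t\le1/\kappa$. For type (b) this is clear, since $J_t=-\int_0^t\partial_t^2\psi\,ds$ and $\partial_t^2\psi$ is of size $\omega^2$.

For \eqref{field} we use a forward-backward decomposition, as in \cite{LZ}. By It\^o's formula,
\[
F(\psi):=J_t-\frac\omega\tau\int_0^tA\psi\,ds-\frac1\tau\int_0^t\zeta\,ds
=-\frac{\sqrt\omega}\tau\int_0^tW(ds,X_s).
\]
By homogeneity this is a centered Gaussian variable with variance $C\omega t/\tau^2$. The covariance of $\psi$ is even in time. So $\tilde\psi(s,x)=-\psi(t-s,X_t+x)$ has the same law as $\psi$, and its trajectory is $X_{t-s}-X_t$. Replacing $\psi$ by $\tilde\psi$ changes the sign of $J_t$ and of $\int A\psi$, and preserves $\int\zeta$. Hence
\[
J_t=\frac\omega\tau\int_0^tA\psi\,ds+\frac12\big(F(\psi)-F(\tilde\psi)\big).
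\]
The claim follows, since $\omega/\tau\le C\kappa^2$ and $\sqrt\omega/\tau\le C\kappa^{3/2}$.
\end{proof}

\subsection{Bounds on Tangent Vectors}
Let $\xi_t=M_t\xi$ with $\xi\ne0$. Let $0<\ell\le1$, and let $\Delta_t$ be a real function. Define
\begin{equation}\label{Q}
D=|p|^2+\ell,\quad a=n\cdot\xi_t,\quad b=\frac{p\cdot\xi_t}D,\qquad
Q=\frac{(a-\Delta b)^2}{\ell^2}+\frac{|\xi_t|^2}D .
\end{equation}
For $\ell=\kappa$ and $\Delta=0$ this is $N_t(\xi_t)^2$. The term $\Delta b$ is a corrector, which will absorb the oscillating part of $\dot a$. The following two estimates are proved in the Appendix.

\begin{lemma}\label{l:Q}
{\rm(1)} Suppose that $\zeta$ exists and $\Delta$ is absolutely continuous. Put $f=\dot\Delta-p\cdot\nabla\zeta$. Then, with an absolute constant $C$,
\[
\Big|\frac d{dt}\log Q\Big|\le C\Big(1+\frac{|\Delta|}\ell\Big)^2\Big(\frac{\ell|G|}D+\frac{|\nabla\zeta|}{\sqrt D}\Big)+C\frac{|f|}\ell .
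\]
{\rm(2)} Suppose that $\tau=0$, $\Delta=0$, and $\ell,\xi$ are $\cF_0$-measurable. Then $\log Q$ is a continuous semimartingale. The densities of its drift and of its quadratic variation are bounded in absolute value by
\[
C\Big(\frac{\ell|G|}D+\frac{\omega\,(D+|\nabla A\psi|^2)}{\ell^2}\Big).
\]
\end{lemma}

\begin{corollary}\label{c:Z}
Suppose that $\zeta$ exists. Let $T\le1/\kappa$, $0<\ell\le\kappa$ and $g\in\R$; here $\ell$ and $g$ may be arbitrary random variables. Put $\delta_t=2+|\zeta(t,X_t)-g|/\ell$. Then
\[
Z_T\le C\int_0^T\delta_t^2\Big(\frac{\ell|G|}{|p|^2+\ell}+\frac{|\nabla\zeta|}{|p|}\Big)dt
+C\Big(1+\Big(\frac{H\kappa}\ell\Big)^3+\log\frac{\kappa\,\delta_0\delta_T}\ell\Big).
\]
\end{corollary}

\begin{proof}
Divide $[0,T]$ into $m=1+\lfloor(H\kappa/\ell)^3\rfloor$ equal intervals. On each of them $J$ oscillates by at most $H\kappa m^{-1/3}\le\ell$. Let $\tilde J$ be the piecewise linear interpolation of $J$. Then $|J-\tilde J|\le\ell$, and $\tilde J$ has total variation at most $m\ell$.

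Apply Lemma \ref{l:Q}(1) with
\[
\Delta=\zeta(t,X_t)-g+J-\tilde J=I-\tilde J+\zeta(0,0)-g .
\]
Then $1+|\Delta|/\ell\le\delta_t$ and $\int_0^T|f|\,dt\le m\ell$. At $t=0$ and $t=T$, the form $Q$ and the form $N_t^2$ agree up to a factor $C(\kappa\delta_t/\ell)^2$. Integrating in time gives the result.
\end{proof}

\section{Shear and Noise over One Lyapunov Time}\label{s:block}

Throughout this section we are in the setting of Theorem \ref{t1} or \ref{t2}. We first show that the separatrices contribute a uniformly integrable amount.

\begin{proposition}\label{p:ui}
There are $r>1$ and $C$ such that $\|Z_{K/\kappa}\|_r\le CK$ for all integers $K\ge1$ and all small $\omega$.
\end{proposition}

\begin{proof}
By subadditivity and Lagrangian stationarity we may take $K=1$, so that $T=1/\kappa$. Using Lemma \ref{l:h}, choose $\theta\in(0,1)$ with $\E h^{-12\theta}<\infty$. We use the $\cF_0$-measurable weight
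\[
\ell=\kappa\max(h,\eps^{1/4})^\theta .
\]

We claim that on $\cE_1$, for some $c\in(0,1)$,
\begin{equation}\label{weight}
\frac\ell{|p_t|^2+\ell}\le C\kappa\big(1+|p_t|^{c-2}\big),\qquad0\le t\le T .
\end{equation}
If $h>\eps^{1/4}$, Lemma \ref{l:good} gives $\ell\le\kappa(2|p_t|)^\theta$, and \eqref{weight} follows. If $h\le\eps^{1/4}$, then $\ell=\kappa\eps^{\theta/4}$. Since $\eps$ and $\kappa$ are comparable to powers of $\omega$, we have $\eps^{\theta/4}\le\ell^{c/2}$ for some small $c$. Then \eqref{weight} follows from $\ell^{c/2}|p|^{2-c}\le|p|^2+\ell$.

Choose $r>1$ with $r(2-c)<2$. Since $p_t$ has a bounded density in $\R^2$, the variable $|G_t||p_t|^{c-2}$ is bounded in $L^r$. Off $\cE_1$ we use $\ell/D\le1$, H\"older's inequality and Lemma \ref{l:good}. By Minkowski's inequality,
\begin{equation}\label{key}
\Big\|\int_0^T\frac{\ell|G|}{|p|^2+\ell}\,dt\Big\|_r\le C .
\end{equation}

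Let $\tau>0$, and apply Corollary \ref{c:Z} with $g=0$. On $\cE_1$ we have $|\zeta|\le\kappa\eps^{1/2}\le\ell$, so $\delta_t\le3$. Also $|\nabla\zeta|/|p|\le C\kappa/|p|$, and the time integral of this is bounded in $L^r$ because $r<2$. Next, $(H\kappa/\ell)^3\le H^3h^{-3\theta}$ is bounded in $L^2$ by Lemma \ref{l:H}, and so is $\log(\kappa/\ell)$. Together with \eqref{key}, this bounds $Z_T$ on $\cE_1$. By \eqref{equiv}, $Z_T$ is $O(1/\kappa)$ in every $L^q$, so $\cE_1^c$ contributes $o(1)$.

Let $\tau=0$, and apply Lemma \ref{l:Q}(2). The second term there is at most
\[
C\kappa h^{-2\theta}\big(1+|p|^2+|\nabla A\psi|^2\big),
\]
and its time integral is bounded in $L^2$. The form $Q$ agrees with $N_t^2$ up to a factor $h^{-2\theta}$. So \eqref{key} and the Burkholder--Davis--Gundy inequality give $\|Y_T(\xi)\|_r\le C$ for every $\cF_0$-measurable $\xi$.

Applying this to an $N_0$-orthonormal basis bounds $\sup_\xi Y_T(\xi)$ from above. To bound the infimum, note that $\kappa^2$ times the determinant of the form \eqref{norm} equals $x^2+1-x\in[\frac34,1]$, where $x=\kappa/(|p_t|^2+\kappa)$. Since $\det M_T=1$, this gives $|\inf_\xi Y_T+\sup_\xi Y_T|\le C$.
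\end{proof}

We now identify the limit. Let $E_{12}$ and $E_{21}$ be the off-diagonal elementary $2\times2$ matrices. For $S\in\R$, $V>0$ and a standard Brownian motion $\beta$, let $\Phi_u$ solve
\begin{equation}\label{model}
d\Phi=\big(\sqrt V\,E_{12}\,d\beta+S\,E_{21}\,du\big)\Phi,\qquad\Phi_0=I .
\end{equation}
Then $\det\Phi_u=1$. We take $S$ to be the shear of $\cC$, and
\[
V=V_0\ \ (\tau=0),\qquad V=\tau^2V_\tau\ \ (\tau>0\text{ fixed}),\qquad V=V_*\ \ (\tau\to\infty).
\]
By \eqref{a1}, $W(1,x)-W(1,x')$ has positive variance for $x\ne x'$. So $w_j>0$ for some $j\ne0$, and $V>0$ almost surely. Finally, define the moving frame
\[
L_t\xi=\Big(\frac{n_t\cdot\xi}\kappa,\ \frac{p_t\cdot\xi}{|p_t|^2}\Big).
\]

\begin{proposition}\label{p:lim}
Fix $K$ and let $T=K/\kappa$. On an extension of the probability space there is a Brownian motion $\beta$, depending on $\omega$ and independent of $\cF_0$, such that
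\[
L_TM_TL_0^{-1}-\Phi_K\to0\quad\text{in probability as }\omega\to0 .
\]
\end{proposition}

\begin{proof}
We stop all processes when one of (i)--(iii) first fails. We also restrict to the $\cF_0$-event that $\eps$ is below a positive threshold depending on $\psi_0$ and $K$. The law of $\psi_0$ does not depend on $\omega$, so both restrictions cost probability $o(1)$. Constants in this proof may depend on $\psi_0$ and $K$. By (ii), $X_t$ is within $O(\eps^{1/2})$ of $\cC$. Also $\psi_t-\psi_0=O(\eps^{1/2})$ in $C^3$ near $\cC$, and $|p_t|\ge h/2$.

\emph{Step 1: averaging.} Let $F(\phi,x)$ be continuous for $\phi$ close to $\psi_0$ in $C^3$ and $x$ close to $\cC$. Let $\bar F$ be the time average of $F(\psi_0,\cdot)$ along $\cC$. By Gronwall's lemma, on any time interval of length $\cT$ the path $X$ is within $O(\eps^{1/2})$ of one revolution of the frozen motion. Hence, uniformly for $u\le K$,
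\begin{equation}\label{avg}
\kappa\int_0^{u/\kappa}F(\psi_t,X_t)\,dt-u\bar F\to0 .
\end{equation}

\emph{Step 2: the equation in the frame.} Let $a=n\cdot\xi_t$ and $b=p\cdot\xi_t/|p|^2$, so that $\xi_t=bp+an/|p|^2$. For $\tau>0$, formulas \eqref{adot} and \eqref{bdot} of the Appendix, with $\ell=0$, give
\[
\dot a=b\,\dot I+O(|\nabla\zeta|)\,a,\qquad
\dot b=\Sigma a+O(|\nabla\zeta|\,|\xi_t|),\qquad
\Sigma=\frac{p\cdot(G+G^T)n}{|p|^4}.
\]
For $\tau=0$ the same equations hold with $\nabla\zeta\,dt$ replaced by $\sqrt\omega\,\nabla W(dt,X_t)-\omega\nabla A\psi\,dt$, and with an It\^o correction $O(\omega|\xi_t|)\,dt$ in $db$. In this case we put $I_t=\sqrt\omega\int_0^tp\cdot\nabla W(ds,X_s)$.

Use the time $u=\kappa t$ and the vector $z=L_t\xi_t=(a/\kappa,b)$. In both cases
\begin{equation}\label{frame}
dz=\big(E_{12}\,dy+E_{21}\,ds+d\mathcal R\big)z,\qquad
y_u=\frac{I_{u/\kappa}}\kappa,\quad s_u=\kappa\int_0^{u/\kappa}\Sigma\,dt .
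\end{equation}
The matrix semimartingale $\mathcal R$ is \emph{negligible}. By this we mean that the total variation of its drift and its quadratic variation on $[0,K]$ tend to zero in probability. Indeed, for $\tau>0$ its variation is $O(\eps^{1/2})$ by (iii). For $\tau=0$ the two quantities are of order $\omega T/\kappa=K\kappa$ and $\omega T=K\kappa^2$.

For the frozen flow, $a$ is constant and $\dot b=\Sigma a$. Differentiating the periodicity relation across streamlines shows that one revolution maps $\xi$ to $\xi-\cT'a\,p$. So the average of $\Sigma$ along $\cC$ is $S$. By \eqref{avg}, $s_u-Su\to0$ uniformly. The total variation of $s$ is bounded.

\emph{Step 3: the noise.} If $\tau=0$, then $y$ is a martingale. Its quadratic variation is the integral in \eqref{avg} with $F=\int2\alpha\,(k\cdot v)^2d\mu$. By Parseval's identity, $\bar F=V_0$.

Let $\tau>0$. For $x$ near $\cC$, let $\varphi_sx$ be the motion in the frozen field $\psi_t$, and let $\cT(t,x)$ be its period. Define
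\[
\Pi_tf(x)=\frac1\tau\int_0^\infty e^{-s/\tau}f(\varphi_sx)\,ds
=\frac{\int_0^{\cT(t,x)}e^{-s/\tau}f(\varphi_sx)\,ds}{\int_0^{\cT(t,x)}e^{-s/\tau}\,ds}.
\]
The first expression gives $v\cdot\nabla\Pi_tf=(\Pi_tf-f)/\tau$. By the implicit function theorem, the period and the orbit are $C^1$ functions of $(\psi_t,x)$. Since $1/\tau$ is bounded, the second expression gives
\[
|(\partial_t\Pi_t)f|\le C\|\zeta_t\|_{C^3}\|f\|_{C^1}.
\]
Apply It\^o's formula to $\chi_t=(\Pi_t\zeta_t-\zeta_t)(X_t)$. Transport along $v$ contributes $\chi\,dt/\tau-dI$, and the damping in \eqref{field} contributes $-\chi\,dt/\tau$. Therefore
\[
dI=-d\chi+\kappa^{3/2}(\Pi_t-1)W(dt)-\kappa^2\eps^2(\Pi_t-1)A\psi\,dt+(\partial_t\Pi_t)\zeta\,dt .
\]
Integrate and divide by $\kappa$. By (iii), the first term is $O(\eps^{1/2})$ and the last is $O(\eps)$. The third is $O(\eps^2)$ in probability. So, up to a uniform error that vanishes in probability, $y$ is a martingale. Its quadratic variation is the integral in \eqref{avg} with $F$ equal to the variance of $(\Pi-1)W(1,\cdot)$, the operator $\Pi$ being held fixed. This $F$ is also continuous in $1/\tau$, up to $1/\tau=0$.

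On $\cC$, the operator $\Pi-1$ multiplies the $j$th harmonic by $ij\Omega\tau/(1-ij\Omega\tau)$. So $\bar F=\tau^2V_\tau$, which tends to $V_*$ as $\tau\to\infty$.

In all cases, then, the quadratic variation converges to $Vu$. The Dambis--Dubins--Schwarz theorem gives a Brownian motion $\beta$, independent of $\cF_0$, with $\sup_{u\le K}|y_u-\sqrt V\beta_u|\to0$ in probability.

\emph{Step 4: conclusion.} Let $U=I-yE_{12}$, where $I$ is now the identity matrix. Since $E_{12}^2=0$, equation \eqref{frame} becomes
\[
d(Uz)=\big(UE_{21}U^{-1}ds+d\tilde{\mathcal R}\big)Uz,
\]
where
\[
d\tilde{\mathcal R}=\big(U\,d\mathcal R-E_{12}\,d\langle y,\mathcal R\rangle\big)U^{-1}.
\]
The bracket vanishes for $\tau>0$. For $\tau=0$ it is small by the Kunita--Watanabe inequality. So $\tilde{\mathcal R}$ is negligible.

Let $\Xi$ be the fundamental matrix of the equation without $\tilde{\mathcal R}$. It solves an ordinary linear equation. It is therefore a continuous function of $(s,y)$ in the uniform norm, on sets where the variation of $s$ is bounded. The full fundamental matrix is $\Xi$ times the stochastic exponential of $\int\Xi^{-1}d\tilde{\mathcal R}\,\Xi$. This integral is negligible, so its exponential tends to the identity in probability. Applying the same transformation to \eqref{model} and using Steps 2 and 3 completes the proof.
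\end{proof}

\begin{lemma}\label{l:nil}
For fixed $S\in\R$ and $V>0$,
\[
\lim_{K\to\infty}\frac1K\,\E\log\|\Phi_K\|
=\lim_{K\to\infty}\frac1K\inf_{|z|=1}\E\log|\Phi_Kz|=\lambda_0(S^2V)^{1/3}.
\]
\end{lemma}

\begin{proof}
If $S=0$, then $\|\Phi_K^{\pm1}\|\le1+\sqrt V|\beta_K|$. Otherwise, rescaling time and one coordinate reduces the problem to $S=V=1$. The top Lyapunov exponent of that system is $\lambda_0$ \cite{AX}; see also \cite{BG,B}.

It remains to prove uniformity in $z$. The slope $y=z_1/z_2$ of a solution satisfies $dy=d\beta-y^2du$. This is a Feller diffusion on the projective line. It has a unique invariant law $\pi$, with density proportional to $\int_{-\infty}^ye^{2(w^3-y^3)/3}dw$. By It\^o's formula,
\[
\log|\Phi_Kz|=\int_0^K\Big(\frac{y}{1+y^2}+\frac{1-y^2}{2(1+y^2)^2}\Big)du+m_K,
\]
where $m$ is a martingale with $\langle m\rangle_K\le K$. The integrand is continuous on the projective line. By unique ergodicity, $K^{-1}\log|\Phi_Kz|$ converges in $L^1$ to its $\pi$-mean, uniformly in $z$. Taking for $z$ the two coordinate vectors shows that $K^{-1}\log\|\Phi_K\|$ has the same limit, which is therefore $\lambda_0$.
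\end{proof}

\section{Proofs of the Limit Theorems}\label{s:proofs}

\begin{proof}[Proof of Theorems \ref{t1} and \ref{t2}]
Fix $K$ and let $T=K/\kappa$. If $z=L_t\xi$, then
\[
N_t(\xi)^2=z_1^2+\frac{|p_t|^2z_2^2+\kappa^2z_1^2/|p_t|^2}{|p_t|^2+\kappa}.
\]
So $N_t(\xi)/|L_t\xi|\to1$ in probability, uniformly in $\xi$, for $t=0$ and $t=T$. By Proposition \ref{p:lim},
\begin{equation}\label{L1}
\sup_{\xi\ne0}\Big|Y_T(\xi)-\log\frac{|\Phi_KL_0\xi|}{|L_0\xi|}\Big|\to0
\end{equation}
in probability. The law of $\Phi_K$ does not depend on $\omega$. Proposition \ref{p:ui} and Fatou's lemma give
\begin{equation}\label{fatou}
\big\|\log\|\Phi_K\|\big\|_r\le CK .
\end{equation}
Hence \eqref{L1} also holds in $L^1$.

Let $\E_\beta$ denote expectation over $\beta$ alone, and put
\[
\phi_K^+=K^{-1}\E_\beta\log\|\Phi_K\|,\qquad
\phi_K^-=K^{-1}\inf_{|z|=1}\E_\beta\log|\Phi_Kz| .
\]
By \eqref{sub} and \eqref{L1}, $\limsup_{\omega\to0}\lambda/\kappa\le\E\phi_K^+$.

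For the lower bound, fix $\xi\ne0$ and write $Y_{mT}(\xi)$ as the sum of its increments over $m$ consecutive intervals of length $T$. The vector $M_{jT}\xi$ is a function of the past of the field shifted to $(jT,X_{jT})$. By Lagrangian stationarity, the $j$th increment has the law of $Y_T(\xi_j)$ for some $\cF_0$-measurable $\xi_j$. Since $\beta$ is independent of $\cF_0$, \eqref{L1} gives
\[
\E Y_T(\xi_j)\ge K\,\E\phi_K^--o(1),
\]
uniformly in $j$. Also $\lambda\ge\limsup_m(mT)^{-1}\E Y_{mT}(\xi)$ by \eqref{equiv}. Hence $\liminf_{\omega\to0}\lambda/\kappa\ge\E\phi_K^-$.

Now let $K\to\infty$. By Lemma \ref{l:nil}, both $\phi_K^\pm$ converge almost surely to $\lambda_0(S^2V)^{1/3}$. They are bounded in $L^r$ by \eqref{fatou}, so they converge in $L^1$. Thus
\[
\lambda/\kappa\to\lambda_0\,\E\big[(S^2V)^{1/3}\big]<\infty,
\]
which is the stated limit in each case.

It remains to prove that the limit is positive. We know that $V>0$, so suppose that $S=0$ almost surely. Let $O$ be the open set of points that lie on closed streamlines without critical points. By homogeneity and continuity, the period is almost surely locally constant on $O$. Let $O'$ be a component of $O$, with period $\cT$. The time-$\cT$ map of the frozen flow is the identity on the closure of $O'$.

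A boundary point of $O'$ is therefore a critical point, since otherwise it would be periodic and would lie in $O$. Critical points are isolated, so their complement is connected, and $O'$ is that whole complement. The time-$\cT$ map is then the identity on $\M$, and $\psi_0$ has no saddle. This contradicts section \ref{s:lag}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Here $\kappa=\omega$. Write $\eta_t=(\partial_s\Psi)(\omega t,X_t)$, so that $\zeta(t,X_t)=\omega\eta_t$. Fix $m,d\in(0,1]$ and $R\ge1$. Let $\bar g$ be any random variable with $|\bar g|\le R$. Apply Corollary \ref{c:Z} with
\[
T=d/\omega,\qquad\ell=m\omega,\qquad g=\omega\bar g .
\]
Then $\delta_t=2+|\eta_t-\bar g|/m$. The term containing $\nabla\zeta$ has expectation bounded independently of $\omega$, because $1/|p_t|\in L^{3/2}$. So do the terms outside the integral, by Lemma \ref{l:H}. Thus \eqref{sub} gives
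\begin{equation}\label{smooth}
\frac\lambda\omega\le\frac CT\int_0^T\E\Big[\Big(m+\frac{(\eta_t-\bar g)^2}m\Big)\frac{|G_t|}{|p_t|^2+m\omega}\Big]dt+C(m,R,d),
\end{equation}
where the first constant is absolute.

Let $\E^y$ denote expectation given $\nabla\Psi(0,0)=y$. For any $F\ge0$, $\rho\in(0,1]$ and $\omega\le\min(m,\frac12)$,
\begin{equation}\label{palm}
\E\frac F{|p_0|^2+m\omega}\le C\log\frac1\omega\ \sup_{|y|\le\rho}\E^yF+\rho^{-2}\E F .
\end{equation}
Take $m=d=\rho=1$ and $\bar g=0$, and use Lagrangian stationarity. This proves the first assertion.

For the second assertion, let $t_*$ be the first time at which $|p_t|$ attains its minimum on $[0,T]$. Let $\bar g$ be $\eta_{t_*}$ truncated to $[-R,R]$. Define
\[
O_{d,\omega}=\sup\{|\eta_t-\eta_0|:\ |t|\le d/\omega,\ |p_t|\le|p_0|\}.
\]
For $t\in[0,T]$, the difference $|\eta_t-\eta_{t_*}|$ is at most the value of $O_{d,\omega}$ for the field shifted to $(t,X_t)$. Moreover,
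\[
|\eta_t-\bar g|\le(|\eta_t|-R)_++\min(2R,|\eta_t-\eta_{t_*}|).
\]
Lagrangian stationarity, \eqref{smooth} and \eqref{palm} now give
\begin{align}\label{three}
\limsup_{\omega\to0}\frac\lambda{\omega\log(1/\omega)}\le Cm
&+\frac Cm\sup_{|y|\le1}\E^y\big[|G_0|(|\eta_0|-R)_+^2\big]\notag\\
&+\frac Cm\sup_{|y|\le\rho,\ \omega}\E^y\big[|G_0|\min(2R,O_{d,\omega})^2\big].
\end{align}

We claim that the last term vanishes as $d,\rho\to0$. The conditioned field can be realized as $\Psi^0+y\cdot\vartheta$. Here $\Psi^0$ is $\Psi$ conditioned on $\nabla\Psi(0,0)=0$, and $\vartheta$ is deterministic with bounded derivatives. By \eqref{a2} and homogeneity, almost surely every component of every level set of $\psi_0$ is compact. By \eqref{a3}, each contains at most one critical point. By section \ref{s:lag}, the component $\cC^0$ of the level set of $\Psi^0(0,\cdot)$ through the origin is therefore almost surely compact, and the origin is its only critical point.

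Fix such a realization and an open ball $B'$ containing $\cC^0$; on the torus take $B'=\M$. Along the trajectory, $\frac d{dt}\Psi(\omega t,X_t)=\omega\eta_t$. So, as long as the trajectory remains in $B'$ and $|t|\le d/\omega$,
\[
|\Psi^0(0,X_t)-\Psi^0(0,0)|\le C(d+|y|),
\]
with $C$ independent of $\omega$. As $s\downarrow0$, the component of the origin in
\[
\{x\in\overline{B'}:\ |\Psi^0(0,x)-\Psi^0(0,0)|\le s\}
\]
decreases to $\cC^0$. Hence, for small $d$ and $|y|$, the trajectory stays in any prescribed neighborhood of $\cC^0$.

If in addition $|p_t|\le|p_0|=|y|$, then $|\nabla\Psi^0(0,X_t)|\le C(d+|y|)$. So $X_t$ is close to the origin, and $\eta_t$ is close to $\eta_0$. Thus $O_{d,\omega}\to0$ as $d,|y|\to0$, uniformly in $\omega$. Dominated convergence proves the claim.

In \eqref{three}, first let $d,\rho\to0$, then $R\to\infty$, and finally $m\to0$.
\end{proof}

\section{Applications}\label{s:app}

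\subsection{Tracers in an Ornstein--Uhlenbeck Field}
The model of turbulence used in \cite{SS} and \cite[section 6.1]{PS} is \eqref{field} on the torus, with $\tau=0$ and $A$ equal to minus the Laplacian. Suppose that \eqref{a1} holds and that $\int2\alpha\,k\otimes k\,d\mu$ is $q$ times the identity. Then $V_0=q\,\Gamma_\cC/\cT$, where $\Gamma_\cC=\oint_\cC|v|\,dl$ is the circulation. For massless particles, Theorem \ref{t1} becomes
\[
\lambda\sim\lambda_0\,(q\omega)^{1/3}\;\E\bigg[\frac{|\cT'|^{2/3}\,\Gamma_\cC^{1/3}}{\cT}\bigg].
\]
The same formula holds in the plane under \eqref{a2}. The expectation is unchanged when $\psi_0$ is multiplied by a constant. So, to leading order, the stretching rate depends on the strength of the forcing and on the shape of the streamlines, but not on the speed of the flow.

\subsection{The Navier--Stokes Equations at Small Viscosity}\label{s:ns}
On $\R^2/2\pi\mathbb Z^2$, consider the vorticity equation for a flow with zero mean:
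\begin{equation}\label{ns}
\partial_tw+v\cdot\nabla w=\nu\Delta w+\sigma\sum_{j=1}^4e_j(x)f_j(t),\qquad
v=\nabla^\perp\psi,\quad w=-\Delta\psi .
\end{equation}
Here $\sigma>0$, and the $e_j$ are $\cos x_1$, $\sin x_1$, $\cos x_2$ and $\sin x_2$. The forces satisfy $\tau_f\dot f_j=-f_j+\dot\beta_j$, with independent Brownian motions $\beta_j$ and $\tau_f\ge0$. The case $\tau_f=0$ is white noise.

Let $\Lambda_0$ and $\Lambda_*$ be the constants of Theorems \ref{t1} and \ref{t2} for $\alpha=1$ and $\psi_0=\sum_j g_je_j$, with independent standard Gaussians $g_j$. This field satisfies \eqref{a1}. It also satisfies \eqref{a3}, since its four critical values are $\pm(g_1^2+g_2^2)^{1/2}\pm(g_3^2+g_4^2)^{1/2}$.

\begin{proposition}
Equation \eqref{ns} has a stationary solution, unique in law. As $\nu\to0$, its Lagrangian Lyapunov exponent satisfies
\[
\lambda\to\Lambda_0\,(\sigma^2/2)^{1/3}\quad\text{if }\tau_f=0,\qquad
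\lambda\sim\Lambda_*\,(\nu/\tau_f^2)^{1/3}\quad\text{if }\tau_f>0\text{ is fixed}.
\]
\end{proposition}

\begin{proof}
We begin with Marchioro's argument \cite{Ma}, also used in \cite{HS}. The quantity
\[
\mathcal V=\|w\|_{L^2}^2-\|v\|_{L^2}^2=\sum_k(1-|k|^{-2})|w_k|^2
\]
is unaffected by the forcing and by the nonlinearity. So $\dot{\mathcal V}\le-4\nu\mathcal V$, and every stationary solution lies in the span of the $e_j$. There $w=\psi$ and the nonlinearity vanishes. With $c=1+\nu\tau_f$ we obtain
\[
\tau_f\,\partial_t^2\psi+c\,\partial_t\psi=-\nu\psi+\sigma\sum_je_j\dot\beta_j ,
\]
which has a unique stationary law.

Put $U^2=\sigma^2/(2\nu c)$ and $\psi(t,x)=U\tilde\psi(Ut,x)$. Then $\tilde\psi$ solves \eqref{field} with $\omega=\nu/(cU)$ and $\tau=U\tau_f/c$. Its Lyapunov exponent is $\lambda/U$.

If $\tau_f=0$, then $U\omega^{1/3}=(\sigma^2/2)^{1/3}$, and Theorem \ref{t1} applies. If $\tau_f>0$, then $\tau\asymp\omega^{-1/3}$ and $U(\omega/\tau^2)^{1/3}=(c\nu/\tau_f^2)^{1/3}$, and Theorem \ref{t2} applies.
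\end{proof}

For white forcing, $\sigma^2$ is the rate of enstrophy injection per unit area. The limit therefore has the cube root form that dimensional analysis suggests for the stretching rate in two dimensional turbulence, although the velocity gradient is of order $\nu^{-1/2}$. Any fixed correlation time in the forcing makes the limit zero. We stress that this forcing is very degenerate and that the Eulerian flow is laminar.

\section{Conclusions}\label{s:con}

At large Kubo number, the Lyapunov exponent of a planar Gaussian flow is governed by the regularity of the field in time. It follows an exact two-thirds law for Ornstein--Uhlenbeck fields. A second relaxation time produces every smaller positive exponent, and for smooth fields $\lambda\tau_c$ grows more slowly than $\log\Ku$.

Three questions are not settled here. For smooth fields we have only an upper bound, and we do not decide whether $\lambda\tau_c$ saturates, as proposed in \cite{MBZ}. That is likely to require the fine theory of separatrix crossings \cite{NST}. Particles with mass do not satisfy Lagrangian stationarity, which we use throughout. Finally, the proof for \eqref{ns} relies on the stationary solution being Gaussian, and does not extend to general forcing.

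\appendix
\section{Estimates on the Quadratic Form}

\begin{proof}[Proof of Lemma \ref{l:Q}]
(1) We write $\xi$ for $\xi_t$, and put $w=\nabla^\perp\zeta$, so that $|w|=|\nabla\zeta|$. Differentiating $v\cdot\nabla\psi=0$ in space gives $\nabla^2\psi\,p=-G^Tn$. Therefore
\[
\dot\xi=G\xi,\qquad\dot p=Gp+w,\qquad\dot n=-G^Tn+\nabla\zeta,
\]
and
\begin{equation}\label{adot}
\dot a=\xi\cdot\nabla\zeta .
\end{equation}
Let $r=\xi-bp$. From $|p|^2\xi=(p\cdot\xi)p+an$ we get $r=(an+\ell\xi)/D$. Differentiating $b=p\cdot\xi/D$ gives
\begin{equation}\label{bdot}
\dot b=\frac{p\cdot(G+G^T)r+w\cdot\xi-2b\,p\cdot w}D .
\end{equation}

Put $N=\sqrt Q$ and $\delta=1+|\Delta|/\ell$. The definition \eqref{Q} gives
\[
|\xi|\le\sqrt D\,N,\qquad|b|\le N,\qquad|a|\le\ell\delta N,\qquad|r|\le\frac{2\ell\delta N}{\sqrt D}.
\]
Hence
\[
|\dot b|\le C\Big(\delta\,\frac{\ell|G|}D+\frac{|\nabla\zeta|}{\sqrt D}\Big)N .
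\]
In the derivative of $a-\Delta b$, the term $b\,p\cdot\nabla\zeta$ cancels:
\[
\frac d{dt}(a-\Delta b)=r\cdot\nabla\zeta-fb-\Delta\dot b .
\]
It follows that
\[
\frac1\ell\Big|\frac d{dt}(a-\Delta b)\Big|\le\Big[C\delta^2\Big(\frac{\ell|G|}D+\frac{|\nabla\zeta|}{\sqrt D}\Big)+\frac{|f|}\ell\Big]N .
\]

For the second term of $Q$ we use the identities
\[
\xi\cdot G\xi=b^2\,p\cdot Gp+r\cdot G\xi+b\,p\cdot Gr,\qquad
\frac{|\xi|^2}D=b^2+\frac{\xi\cdot r}D .
\]
The terms $b^2\,p\cdot Gp$ cancel, and we obtain
\[
\frac d{dt}\frac{|\xi|^2}D=\frac2D\Big(r\cdot G\xi+b\,p\cdot Gr-\frac{\xi\cdot r}D\,p\cdot Gp\Big)-\frac{2|\xi|^2\,p\cdot w}{D^2}.
\]
This is at most $C(\delta\ell|G|/D+|\nabla\zeta|/\sqrt D)\,Q$ in absolute value. Adding the two estimates proves (1).

(2) Now
\[
dp=Gp\,dt-\omega\nabla^\perp A\psi\,dt+\sqrt\omega\,\nabla^\perp W(dt,X_t).
\]
By homogeneity, the last term is $\sqrt\omega$ times the differential of a Brownian motion with fixed covariance. The vector $n$ is $p$ rotated by a right angle, so $Q$ is a smooth function of $(p,\xi)$.

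The terms $Gp\,dt$ and $G\xi\,dt$ contribute at most $C\ell|G|/D$ to the drift of $\log Q$. This is the computation in (1) with $\zeta=\Delta=0$. Since $|\xi|^2\le DQ$, $a^2\le\ell^2Q$ and $D\ge\ell$, the derivatives in $p$ satisfy
\[
|\partial_p\log Q|\le\frac{C\sqrt D}\ell,\qquad|\partial_p^2\log Q|\le\frac{CD}{\ell^2}.
\]
It\^o's formula, together with $\ell\le1$, gives (2).
\end{proof}

\end{document}
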